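\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rmk}[lem]{Remark}
\newtheorem{ass}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\rd}{\mathrm d}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wid}{\mathsf w}
\newcommand{\M}{\mathcal M}
\renewcommand{\H}{\mathcal H}

\begin{document}
\title{Hidden convexity and the logarithmic Sobolev form\\ of the fundamental gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal logarithmic Sobolev constant for Dirichlet ground states of Schr\"odinger operators with convex potential on convex domains of diameter $D$.
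Its value is $3\pi^2/D^2$, which improves the known bound $2\pi^2/D^2$ and contains the fundamental gap theorem of Andrews and Clutterbuck.
We also obtain a remainder term with a dimension-free constant.
For the Laplacian on a domain of width $\wid$ it gives a remainder of order $\wid^2/(D^4\log(2D/\wid))$ in the fundamental gap inequality.
This improves the order $\wid^6/D^8$ of Amato, Bucur and Fragal\`a and is optimal up to the logarithm.
The approach is to condition the killed diffusion to survive, and to measure the convexity of the resulting $Q$-process on pairs of points.
\end{abstract}

\tableofcontents

\section{Introduction}

The equation
\begin{equation}
\label{eq:heat}
\partial_t p=\Delta p-Vp\quad\mbox{in }\Omega,\qquad p=0\quad\mbox{on }\partial\Omega
\end{equation}
describes a Brownian particle which is absorbed at the boundary and, for $V\geq0$, killed at rate $V$ in the interior.
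Here $\Omega\subset\R^n$ is a bounded convex domain of diameter $D$, and $V$ is convex.
Let $\lambda_1<\lambda_2$ be the first two Dirichlet eigenvalues of $-\Delta+V$, and let $\phi>0$ be the ground state with $\int\phi^2=1$.
Conditioning the particle to survive forever produces a conservative diffusion, the \emph{$Q$-process} \cite{Pinsky}.
Its stationary measure is $\mu=\phi^2\,\rd x$ and its spectral gap is the \emph{fundamental gap} $\lambda_2-\lambda_1$.
Following a conjecture going back to van den Berg \cite{vdB}, and partial results including \cite{SWYY,Lavine}, Andrews and Clutterbuck \cite{AC} proved that
\begin{equation}
\label{eq:gap}
\lambda_2-\lambda_1\geq\frac{3\pi^2}{D^2}.
\end{equation}

Inequality \eqref{eq:gap} controls relaxation in $L^2(\mu)$.
Relaxation in entropy is governed by the \emph{logarithmic Sobolev constant} $\rho(\mu)$, the largest $\rho$ such that
\begin{equation}
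\label{eq:LSI}
\Ent_\mu(f^2):=\int f^2\log\frac{f^2}{\int f^2\,\rd\mu}\,\rd\mu\leq\frac2\rho\int|\nabla f|^2\,\rd\mu
\end{equation}
for all Lipschitz functions $f$.
One always has $\rho(\mu)\leq\lambda_2-\lambda_1$.
Gong, Li and Luo \cite[Section 2.3]{GLL} combined the log-concavity estimate of \cite{AC} with the Bakry-\'Emery criterion and obtained $\rho(\mu)\geq2\pi^2/D^2$.
To our knowledge the optimal constant, which thus lies between $2\pi^2$ and $3\pi^2$, had not been determined.

A second question is by how much the two sides of \eqref{eq:gap} differ when $n\geq2$.
Answering a rigidity question of Yau, Amato, Bucur and Fragal\`a \cite{ABF} proved for $V=0$ that the difference is at least $c_n\wid^6/D^8$, where $\wid$ is the minimal width of $\Omega$.
This is the best bound we know of.
For thin boxes the difference is of order $\wid^2/D^4$, which leaves the correct power anywhere between $2$ and $6$.
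\medskip

Our starting point is the treatment of Kimura equations by Casteras and Monsaingeon \cite{CM}.
They condition on non-absorption, which turns the absorbing boundary into a repulsive logarithmic potential.
They then derive a logarithmic Sobolev inequality from the convexity of that potential, using no eigenfunction but the first.
They also point out that the resulting rate falls short of the spectral gap.
We apply their strategy to \eqref{eq:heat}, and remove the loss by measuring convexity between two distant points.
This gives three results.
\begin{itemize}
\item
A two-point convexity bound implies a logarithmic Sobolev inequality with the \emph{same} constant as the spectral gap bound it yields (Proposition~\ref{prop:criterion}).
It follows that
$$
\rho(\mu)\geq\frac{3\pi^2}{D^2},
$$
which is optimal in every dimension.
\item
The ground state is more log-concave than the estimate of \cite{AC} predicts, by an amount depending on its transverse spread (Corollary~\ref{cor:excess}).
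\item
Consequently, if $\sigma^2$ is the second largest eigenvalue of the covariance matrix of $\mu$, then
$$
\lambda_2-\lambda_1\geq\rho(\mu)\geq\frac{3\pi^2}{D^2}+c\,\frac{\sigma^2}{D^4\log(D/\sigma)}
$$
with $c>0$ universal (Theorem~\ref{theo:main}).
For $V=0$ the power $6$ of the width can therefore be replaced by any power larger than $2$.
We have not been able to remove the logarithm.
\end{itemize}

Several ingredients are borrowed.
The two-point maximum principle and its reflection structure come from \cite{AC}, with an elliptic version in \cite{Ni}.
Studying \eqref{eq:LSI} through the equation of its extremals is due to Rothaus \cite{Rothaus}, and F.-Y.~Wang \cite{WangLSI} combined this with gradient estimates.
The cancellation of a Hamiltonian at a doubled maximum point is familiar from viscosity solutions \cite{IL} and from reflection couplings of controlled diffusions \cite{Conforti}.
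For the remainder, our main device is to add a convex potential supported in a small cap of $\Omega$.
We compare its effect on pairs of points, which is large, with its effect on a single conditioned particle, which is small.
\medskip

Section~\ref{sec:not} explains informally why the existing convexity estimates do not suffice.
Section~\ref{sec:Q} collects the properties of the $Q$-process that we need.
Section~\ref{sec:two} contains the two-point analysis, and Section~\ref{sec:main} the statement and proof of the main theorem.

\section{Displacement convexity is NOT enough}
\label{sec:not}

This section is only motivation, and nothing in it is used later.
Write $\mu=e^{-2\psi}\rd x$.
The modulus of displacement convexity of the entropy relative to $\mu$ is the best lower bound on $2\nabla^2\psi$.
For $\Omega=(-\frac\pi2,\frac\pi2)$ and $V=0$ we have $\phi\propto\cos x$ and $2\psi''=2/\cos^2x$.
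The modulus is therefore $2$, while the gap is $3$.
In this example the loss can be repaired: $\mu$ is a projection of the uniform measure on $\Sph^3$, so that $\rho(\mu)=3$ by \cite{MW}.
However, the dimensional Bakry-\'Emery criterion \cite{BGL} only gains a factor $N/(N-1)$.
The quadratic vanishing of $\phi^2$ at the boundary forces $N\geq n+2$, so this gain disappears in high dimension.

The remainder raises a different difficulty.
Take $D=\pi$ and let $\Omega$ be the intersection of the disc of radius $\pi/2$ with the strip $\{|x_2|<\wid/2\}$.
Most horizontal chords are shorter than $\pi$ by an amount $\varepsilon\approx\wid^2$.
Cutting a length $\varepsilon$ from the ends of the weight $\cos^2x$ raises its gap by only about $\varepsilon^3$, which produces the power $6$.
To gain $\varepsilon$, one must show that the shortening of the chords is felt by $\psi$ in the middle of the domain.
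Trimming the tips and applying \eqref{eq:gap} again does not help, because every point of the two circular ends is the endpoint of a diameter.
We will therefore trim one direction at a time, with barriers that depend on the direction.

\section{The killed process and the $Q$-process}
\label{sec:Q}

Our results hold under
\begin{ass}
\label{ass:general}
$\Omega\subset\R^n$ is open, bounded and convex, with diameter $D$, and $V$ is convex and Lipschitz on $\Omega$.
\end{ass}
\noindent
Most of the work is done under the following stronger hypothesis, which is removed in Section~\ref{sec:main} by scaling and approximation.
\begin{ass}
\label{ass:smooth}
$\Omega$ is smooth, bounded and uniformly convex, with diameter less than $\pi$, and $V\in C^\infty(\R^n)$ is convex.
\end{ass}
\noindent
The letters $c,C$, with or without numerical subscripts, denote positive universal constants.
In particular they do not depend on $n$.

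\subsection{Conditioned dynamics}

Let $H=-\Delta+V-\lambda_1$ with Dirichlet conditions, and $\psi=-\log\phi$.
The $Q$-process has semigroup and generator
$$
P_tf=\phi^{-1}e^{-tH}(\phi f),\qquad Lf=\Delta f-2\nabla\psi\cdot\nabla f.
$$
It solves $\rd X_t=-2\nabla\psi(X_t)\rd t+\sqrt2\,\rd W_t$ and never reaches $\partial\Omega$.
Its Dirichlet form is the closure of $\int|\nabla f|^2\rd\mu$ on $C_c^\infty(\Omega)$.
The domain of this form contains the Lipschitz functions, and its spectral gap is $\lambda_2-\lambda_1$.
Linearizing \eqref{eq:LSI} around $f=1$ gives $\rho(\mu)\leq\lambda_2-\lambda_1$.

For distinct points $x,y\in\Omega$ we write
\begin{equation}
\label{eq:notation}
s=\frac{|y-x|}2,\qquad\omega=\frac{y-x}{|y-x|},\qquad F(x,y)=\big(\nabla\psi(y)-\nabla\psi(x)\big)\cdot\omega.
\end{equation}
We will use the following result as a black box.

\begin{theo}[{Andrews and Clutterbuck \cite[Theorem 1.5]{AC}}]
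\label{theo:AC}
Under Assumption~\ref{ass:smooth}, $F(x,y)\geq2\tan s$ for all distinct $x,y\in\Omega$.
\end{theo}
\noindent
The bound in \cite{AC} is $F\geq\frac{2\pi}D\tan\frac{\pi s}D$, which is stronger for $D<\pi$.
In particular $\psi$ is convex.
With $z=\frac{x+y}2$, integrating $\frac{\rd}{\rd r}[\psi(z+r\omega)+\psi(z-r\omega)]\geq2\tan r$ over $(0,s)$ gives
\begin{equation}
\label{eq:midpoint}
\phi(x)\phi(y)\leq\cos^2(s)\;\phi\Big(\frac{x+y}2\Big)^2.
\end{equation}

\subsection{Smoothing}

Convexity of $\psi$ makes the $Q$-process regularize uniformly up to the boundary.

\begin{lem}
\label{lem:smoothing}
Under Assumption~\ref{ass:smooth}, every bounded measurable $g$ satisfies
$$
\|P_1g\|_\infty\leq C_0\|g\|_{L^1(\mu)},\qquad\|\nabla P_1g\|_\infty\leq C_0\|g\|_{L^1(\mu)},\qquad C_0=e^{2\pi^2}.
$$
\end{lem}
\begin{proof}
Since $\nabla\psi$ is monotone, the distance between two $Q$-processes driven by the same noise does not increase.
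Hence $|\nabla P_tf|\leq P_t|\nabla f|$ for $f\in C^1(\bar\Omega)$.
Two standard consequences of this commutation are Wang's Harnack inequality and the reverse Poincar\'e inequality (\cite{WangH}, \cite[Sections 4.7 and 5.6]{BGL}):
$$
(P_tg)^2(x)\leq e^{|x-y|^2/(2t)}P_t(g^2)(y),\qquad2t|\nabla P_tg|^2\leq P_t(g^2).
$$
Integrating the first in $y$ against $\mu$ gives $\|P_{1/4}\|_{L^2\to L^\infty}\leq e^{\pi^2}$.
By symmetry of $P_t$ the same bound holds from $L^1$ to $L^2$, so that $\|P_{1/2}g\|_\infty\leq C_0\|g\|_{L^1(\mu)}$.
The first claim follows.
The second follows from the reverse Poincar\'e inequality at $t=\frac12$, applied to $P_{1/2}g$.
\end{proof}

\section{Two-point setting}
\label{sec:two}

\subsection{From two-point convexity to entropy}

The next criterion does not require $\mu$ to be a ground state, nor even log-concave.

\begin{prop}
\label{prop:criterion}
Let $\Omega$ be open and convex with diameter at most $D$.
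Let $\mu=e^{-2\psi}\rd x$ be a probability measure on $\Omega$ with $\psi\in C^\infty(\Omega)$, and define $F$ by \eqref{eq:notation}.
Assume that there are $\rho_0>0$ and $\Phi\in C^2([0,D/2))$, with $\Phi(0)=0$ and $\Phi'>0$, such that
\begin{equation}
\label{eq:criterion}
\Phi''(s)-F(x,y)\Phi'(s)\leq-\rho_0\Phi(s)\qquad\mbox{for all distinct }x,y\in\Omega.
\end{equation}
Then $\rho(\mu)\geq\rho_0$.
\end{prop}
\begin{proof}
Let $\Omega'$ be smooth and uniformly convex with closure in $\Omega$, and let $\mu'$ be the normalized restriction of $\mu$ to $\Omega'$.
By exhaustion it suffices to prove $\rho(\mu')\geq\rho_0$.
Suppose that \eqref{eq:LSI} fails for $\mu'$ and some $\rho>0$.
We will show that $\rho\geq\rho_0$.

We first construct a positive extremal.
For $\varepsilon\geq0$ and $f\in H^1(\Omega')$ with $\int f^2\rd\mu'=1$, let
$$
J_\varepsilon(f)=\int|\nabla f|^2\rd\mu'-\frac\rho2\int f^2\log(f^2+\varepsilon)\,\rd\mu'.
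$$
By assumption $\inf J_0<0$.
As $J_\varepsilon\leq J_0$ and $J_\varepsilon(1)\to0$, we may fix $\varepsilon>0$ with $\inf J_\varepsilon<J_\varepsilon(1)$.
The density of $\mu'$ is smooth and positive on $\bar\Omega'$.
By the Jensen and Sobolev inequalities, the second integral grows at most logarithmically in $\|f\|_{H^1}$.
By Rellich's theorem, $J_\varepsilon$ therefore has a minimizer $f\geq0$, and this minimizer is not constant.
It solves
$$
-Lf=\frac\rho2f\Big(\log(f^2+\varepsilon)+\frac{f^2}{f^2+\varepsilon}+\mathrm{const}\Big)\quad\mbox{in }\Omega',\qquad\partial_\nu f=0\quad\mbox{on }\partial\Omega'.
$$
The nonlinearity is smooth and subcritical, so $f\in C^\infty(\bar\Omega')$.
The strong maximum principle and Hopf's lemma give $f>0$ on $\bar\Omega'$.
Thus $g=\log f$ satisfies the Neumann condition and
\begin{equation}
\label{eq:HJ}
Lg+|\nabla g|^2=-h(g),\qquad h(r)=\frac\rho2\big(\log(e^{2r}+\varepsilon)+q(r)\big)+\mathrm{const},
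\end{equation}
where $q(r)=e^{2r}/(e^{2r}+\varepsilon)$.
Note that $h'=\rho q(2-q)\leq\rho$.

Now set
$$
M_*=\sup_{x\neq y}\frac{g(y)-g(x)}{2\Phi(s)}\in(0,\infty),
$$
and fix $M\in(0,M_*)$.
The function $Z(x,y)=g(y)-g(x)-2M\Phi(s)$ has a positive maximum on $\bar\Omega'\times\bar\Omega'$, attained at some $(x,y)$ with $x\neq y$ and $g(y)>g(x)$.
If $y$ were on the boundary, the outer normal derivative of $Z$ in $y$ would be $-M\Phi'(s)\,\omega\cdot\nu(y)$.
This is negative by strict convexity, which is impossible at a maximum.
The same applies to $x$, so both points are interior and
\begin{equation}
\label{eq:gradients}
\nabla g(x)=\nabla g(y)=M\Phi'(s)\,\omega.
\end{equation}
Complete $\omega$ into an orthonormal basis with vectors $e_1,\dots,e_{n-1}$, and consider the $n$ lines
\begin{equation}
\label{eq:lines}
r\mapsto(x+re_i,\,y+re_i)\quad(1\leq i<n),\qquad r\mapsto(x-r\omega,\,y+r\omega).
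\end{equation}
Summing the second derivatives of $Z$ along them gives $\Delta g(y)-\Delta g(x)\leq2M\Phi''(s)$.
With \eqref{eq:gradients} and \eqref{eq:criterion} we get
$$
Lg(y)-Lg(x)\leq2M\big(\Phi''-F\Phi'\big)\leq-2M\rho_0\Phi(s).
$$
On the other hand, by \eqref{eq:gradients} the quadratic terms of \eqref{eq:HJ} at $x$ and $y$ are equal.
Therefore
$$
Lg(y)-Lg(x)=h(g(x))-h(g(y))\geq-\rho\big(g(y)-g(x)\big)\geq-2M_*\rho\,\Phi(s).
$$
Hence $M_*\rho\geq M\rho_0$, and we conclude by letting $M\uparrow M_*$.
\end{proof}

For $F\geq2\tan s$ the choice $\Phi=\sin$ gives $\rho_0=3$.
Any improvement of $F$ on a fixed range of distances improves $\rho_0$ linearly.
We will use the range
$$
I=\Big[\frac\pi2-\frac58,\ \frac\pi2-\frac38\Big].
$$

\begin{cor}
\label{cor:linear}
In the setting of Proposition~\ref{prop:criterion}, let $D=\pi$ and assume that
$F\geq2\tan s+\gamma\mathbf 1_I(s)$ for some $\gamma\in[0,1]$.
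Then $\rho(\mu)\geq3+c\gamma$.
\end{cor}
\begin{proof}
It is enough to treat $\gamma$ below a small universal constant.
Fix a smooth nonzero function $j$ with $0\leq j\leq\mathbf 1_I$.
Define $c_1>0$ by $\int_0^{\pi/2}(j\cos-c_1\sin)\sin\cos^2=0$, and define $k$ by $k(0)=0$ and
$$
k'(s)=\frac1{\sin^2s\cos^2s}\int_0^s\big(j(r)\cos r-c_1\sin r\big)\sin r\cos^2r\,\rd r.
$$
The integral vanishes to third order at $0$ and at $\pi/2$.
Thus $k$ is smooth on $[0,\pi/2]$ and $|k'|\leq C\cos s$.
The function $\Phi=(1+\gamma k)\sin s$ satisfies $\Phi'=(1+O(\gamma))\cos s>0$ and
$$
\Phi''-2\tan s\;\Phi'+3\Phi=\gamma\,(j\cos s-c_1\sin s).
$$
Since $F\geq2\tan s+\gamma j$ and $\sin s\geq\frac12$ on $I$, for small $\gamma$ we obtain
$$
\Phi''-F\Phi'+3\Phi\leq-\gamma c_1\sin s+C\gamma^2j\leq-\tfrac12c_1\gamma\,\Phi.
$$
Proposition~\ref{prop:criterion} applies with $\rho_0=3+\frac12c_1\gamma$.
\end{proof}

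\subsection{Barriers depending on the direction}

For the rest of Section~\ref{sec:two} we enforce Assumption~\ref{ass:smooth} and take $n\geq2$.
Let $U\geq0$ be smooth and convex on $\R^n$.
We switch on this additional killing for one unit of time, and then switch it off.
That is, we solve
\begin{equation}
\label{eq:u}
\partial_tu=-Hu-U_tu,\qquad u(0)=\phi,\qquad U_t=U\,\mathbf 1_{\{t\leq1\}},\qquad t\in[0,2],
\end{equation}
with Dirichlet conditions.
By parabolic regularity, $u$ and $\nabla u$ are continuous on $[0,2]\times\bar\Omega$, and $u$ is smooth in the interior on each of the time intervals $(0,1]$ and $(1,2]$.
By comparison $e^{-\max_{\bar\Omega}U}\phi\leq u\leq\phi$, so that $\partial_\nu u<0$ on $\partial\Omega$.
Moreover $u(t)$ is log-concave, since Dirichlet evolutions with convex potentials on convex domains preserve log-concavity \cite[Section 6]{BL}.

Let $\psi_t=-\log u(t)$, and let $F_t\geq0$ be the corresponding quantity \eqref{eq:notation}.
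We measure it by an angle, setting
$$
\theta=\arctan\frac{F_t}2\in\Big[0,\frac\pi2\Big),\qquad\eta_t(x,y)=\theta-s,\qquad\xi=\frac\pi2-s.
$$
We call $\eta_t$ the \emph{excess}.
At $t=0$ it is the excess of the ground state, and Theorem~\ref{theo:AC} says that $\eta_0\geq0$.

\begin{lem}
\label{lem:comparison}
Let $[t_0,t_1]$ be $[0,1]$ or $[1,2]$.
Let $B(t,s,\omega)$ be continuous on $[t_0,t_1]\times[0,\frac\pi2]\times\Sph^{n-1}$, and assume that
\begin{enumerate}
\item[(i)] $B\leq\xi$ everywhere, $B\leq0$ for $s=0$, and $B\leq\eta_{t_0}$ at time $t_0$;
\item[(ii)] whenever $t>t_0$ and $\eta_t(x,y)<B(t,s,\omega)$, the function $B$ is smooth near $(t,s,\omega)$ and
\begin{equation}
\label{eq:barrier}
\partial_tB-\partial_s^2B-2\tan\theta\,\partial_sB+\frac{|\nabla_\omega B|^2}{2s\cos^2\theta}\leq\frac{\cos^2\theta}2\big(\nabla U_t(y)-\nabla U_t(x)\big)\cdot\omega.
\end{equation}
\end{enumerate}
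Then $\eta_t\geq B$ for all $t\in[t_0,t_1]$.
In particular $\eta_t\geq0$ on $[0,2]$.
\end{lem}
\begin{proof}
Otherwise, for some $\varepsilon>0$, the bounded function $Z=\eta-B+\varepsilon(t-t_0)$ has a negative infimum.
Consider a convergent minimizing sequence, with limit $(t,x,y)$.
If $x=y$, then $\eta\geq-s$ and (i) give $\liminf Z\geq0$, which is excluded.

Suppose that $x\neq y$ and $y\in\partial\Omega$.
Then $\omega\cdot\nu(y)>0$ by strict convexity.
Since $\partial_\nu u<0$, the derivative $\partial_\omega\psi_t$ tends to $+\infty$ at the second point.
At the first point, $-\partial_\omega\psi_t$ stays bounded or tends to $+\infty$ for the same reason.
Hence $\theta\to\pi/2$ and $\eta\to\xi\geq B$, which is again excluded.
The case $x\in\partial\Omega$ is symmetric.

The infimum is thus attained at interior points $x\neq y$, with $t>t_0$ and $\eta<B$.
Near this point define the function of $(t,s,\omega)$
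$$
\Theta=2\tan\big(s+B-\varepsilon(t-t_0)+\min Z\big).
$$
Then $F_t\geq\Theta$ nearby, with equality at the point.
Let $\M$ be the sum of the second derivatives along the lines \eqref{eq:lines}, plus the derivative along the vector $(-2\nabla\psi_t(x),-2\nabla\psi_t(y))$.
At our point $(\partial_t-\M)(F_t-\Theta)\leq0$.

Write $G=\nabla\psi_t(y)-\nabla\psi_t(x)=F_t\,\omega+G_\perp$.
The direction $\omega$ is constant along the lines \eqref{eq:lines}.
Along the drift vector, $s$ has derivative $-F_t$ and $\omega$ has derivative $-G_\perp/s$.
Differentiating in space the equation
$$
\partial_t\psi_t=\Delta\psi_t-|\nabla\psi_t|^2+V-\lambda_1+U_t,
$$
we find
\begin{align*}
(\partial_t-\M)F_t&=\frac{|G_\perp|^2}s+\big(\nabla(V+U_t)(y)-\nabla(V+U_t)(x)\big)\cdot\omega,\\
(\partial_t-\M)\Theta&=\partial_t\Theta-\partial_s^2\Theta+F_t\,\partial_s\Theta+\frac{G_\perp\cdot\nabla_\omega\Theta}s.
\end{align*}
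We use the convexity of $V$, the equality $F_t=\Theta$, and the bound $G_\perp\cdot\nabla_\omega\Theta-|G_\perp|^2\leq\frac14|\nabla_\omega\Theta|^2$.
This gives
$$
\big(\nabla U_t(y)-\nabla U_t(x)\big)\cdot\omega\leq\partial_t\Theta-\partial_s^2\Theta+\Theta\,\partial_s\Theta+\frac{|\nabla_\omega\Theta|^2}{4s}.
$$
Since $\Theta=2\tan\theta$ at the point, the right-hand side equals
$$
\frac2{\cos^2\theta}\Big(\partial_tB-\varepsilon-\partial_s^2B-2\tan\theta\,\big(\partial_sB+(\partial_sB)^2\big)+\frac{|\nabla_\omega B|^2}{2s\cos^2\theta}\Big).
$$
As $\tan\theta\geq0$ and $\varepsilon>0$, this contradicts \eqref{eq:barrier}.
The last assertion is the case $B=0$, applied successively on the two intervals.
\end{proof}

\subsection{Light caps force an excess}

Fix a unit vector $v$ and a depth $0<b\leq b_0:=1/10$.
Let $a_-$ and $a_+$ be the infimum and supremum of $x\cdot v$ on $\Omega$, so that $a_+-a_-\leq\pi$.
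Define the two caps
$$
A_+=\{x\in\Omega:\ x\cdot v>a_-+\pi-5b\},\qquad A_-=\{x\in\Omega:\ x\cdot v<a_+-\pi+5b\},
$$
which may be empty, and put
$$
m(v,b)=\min\{\mu(A_+),\mu(A_-)\}.
$$
For the extremal weight $\cos^2x$ on an interval of length $\pi$, this mass is of order $b^3$.
We show that any substantially smaller mass forces an excess in the direction $v$ throughout the domain.

\begin{prop}
\label{prop:cap}
There are universal constants $\varepsilon_0,c>0$ with the following property.
If $m(v,b)\leq\varepsilon_0b^3$, then
$$
\eta_0(x,y)\geq c\,\frac b{\log(40/b)}\qquad\mbox{whenever }\omega=v\mbox{ and }s\in I.
$$
\end{prop}
\begin{proof}
Replacing $v$ by $-v$ exchanges the caps, and $\eta_0$ is symmetric in $(x,y)$.
We may therefore assume $\mu(A_+)\leq\varepsilon_0b^3$.
Set
$$
\kappa(\xi)=\frac1{20\log(20/\xi)},\qquad\delta=\frac b2\,\kappa\Big(\frac b2\Big)=\frac b{40\log(40/b)},\qquad\beta=|\omega-v|,
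$$
with $\kappa(0)=0$.
On $(0,\pi/2]$ one has $\kappa'=20\kappa^2/\xi$ and $\kappa''\leq0$.

Fix a smooth convex function $\Upsilon$ which vanishes on $(-\infty,-5]$ and has $\Upsilon'=1$ on $[-4,\infty)$.
In \eqref{eq:u} we take
$$
U(x)=\Lambda b\,\Upsilon\Big(\frac{x\cdot v-a_--\pi}b\Big),\qquad\Lambda=\frac{C_1\delta}{b^4},
$$
where the universal constant $C_1$ is chosen in Step 2.
On $\Omega$ we have $0\leq U\leq5\Lambda b\,\mathbf 1_{A_+}$, hence
\begin{equation}
\label{eq:massU}
\int U\,\rd\mu\leq5C_1\varepsilon_0\,\delta.
\end{equation}

\medskip\noindent
\emph{Step 1: the angular term.}
Both of our barriers have the form $B=A(t,\xi)-\kappa(\xi)\beta^2$, where $A\leq\xi/2$, and where $A>0$ only if $s\geq1/2$.
At a point where $\eta_t<B$ we have $A>0$, because $\eta_t\geq0$.
At such a point
\begin{equation}
\label{eq:angles}
\frac12\leq s\leq\theta\leq\frac\pi2-\frac\xi2,\qquad\cos\theta\geq\frac\xi\pi,\qquad\tan\theta\leq\frac\pi\xi.
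\end{equation}
Recall that $\partial_s=-\partial_\xi$, and note that $|\nabla_\omega\beta^2|\leq2\beta$.
The contribution of $-\kappa\beta^2$ to the left-hand side of \eqref{eq:barrier} is then at most
$$
\beta^2\Big(\kappa''-2\tan\theta\,\kappa'+\frac{2\kappa^2}{s\cos^2\theta}\Big)\leq\frac{2\kappa^2\beta^2}{s\,\xi\cos^2\theta}\big(\xi-20s\sin\theta\cos\theta\big)\leq0,
$$
because $20s\sin\theta\cos\theta\geq\frac{10}\pi\sin(\frac12)\,\xi\geq\xi$.
To verify \eqref{eq:barrier} it therefore suffices to check that
\begin{equation}
\label{eq:radial}
\partial_tA-\partial_\xi^2A+2\tan\theta\,\partial_\xi A\leq\frac{\cos^2\theta}2\big(\nabla U_t(y)-\nabla U_t(x)\big)\cdot\omega.
\end{equation}
The right-hand side is always nonnegative.

\medskip\noindent
\emph{Step 2: creating an excess.}
Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$.
For $t\in[0,1]$ take
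$$
A(t,\xi)=\delta\,\chi(\xi/b)\big(e^{t-\xi}-1\big).
$$
This is positive only if $b/2<\xi<t\leq1$, and then $s>1/2$ and $A\leq2\delta\leq b/4\leq\xi/2$.
In particular $B\leq0$ at $t=0$ and at $s=0$, so condition (i) of Lemma~\ref{lem:comparison} holds.

Consider a point where $\eta_t<B$.
If $\xi\geq b$, the left-hand side of \eqref{eq:radial} equals $-2\delta\tan\theta\,e^{t-\xi}\leq0$.

If $b/2<\xi<b$, that left-hand side is at most $C\delta/b^2$ by \eqref{eq:angles}.
Moreover $B>0$ forces $\beta^2<2\delta/\kappa(b/2)=b$.
Hence $\omega\cdot v=1-\beta^2/2\geq1/2$ and
$$
(y-x)\cdot v\geq(\pi-2b)(1-b/2)\geq\pi-4b.
$$
It follows that $y\cdot v\geq a_-+\pi-4b$ and $x\cdot v\leq a_-+4b<a_-+\pi-5b$.
Thus $\nabla U(y)=\Lambda v$ and $\nabla U(x)=0$.
By \eqref{eq:angles}, the right-hand side of \eqref{eq:radial} is at least
$$
\frac{b^2\Lambda}{16\pi^2}=\frac{C_1}{16\pi^2}\frac\delta{b^2}.
$$
We fix $C_1$ large enough for \eqref{eq:radial} to hold.

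Lemma~\ref{lem:comparison} now applies.
Since $e^{1-\xi}-1\geq1/4$ for $\xi\leq3/4$, it yields
\begin{equation}
\label{eq:time1}
\eta_1\geq\frac\delta4-\kappa(\xi)\beta^2\qquad\mbox{for }\frac14\leq\xi\leq\frac34.
\end{equation}

\medskip\noindent
\emph{Step 3: the excess persists.}
Let $\zeta(\xi)=\sin^2\big(2\pi(\xi-\frac14)\big)$ on $[\frac14,\frac34]$, and $\zeta=0$ elsewhere.
For $t\in[1,2]$ take
$$
A(t,\xi)=\frac\delta4\,e^{-48\pi^2(t-1)}\zeta(\xi).
$$
This has the properties required in Step 1, and condition (i) follows from \eqref{eq:time1} and $\eta_1\geq0$.
Where $\eta_t<B$ we have $\zeta>0$, so $B$ is smooth there.
At such points $\zeta''=8\pi^2(1-2\zeta)$, $|\zeta'|\leq4\pi\sqrt\zeta$ and $\tan\theta\leq4\pi$.
Therefore
$$
-48\pi^2\zeta-\zeta''+2\tan\theta\,\zeta'\leq-32\pi^2\zeta-8\pi^2+32\pi^2\sqrt\zeta=-8\pi^2\big(1-2\sqrt\zeta\big)^2\leq0,
$$
which is \eqref{eq:radial}.
For $s\in I$ we have $\zeta\geq1/2$.
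Lemma~\ref{lem:comparison} thus gives
\begin{equation}
\label{eq:time2}
\eta_2(x,y)\geq c_2\delta\qquad\mbox{for }\omega=v\mbox{ and }s\in I,\qquad c_2=\tfrac18e^{-48\pi^2}.
\end{equation}

\medskip\noindent
\emph{Step 4: back to the ground state.}
For $t\in(0,1)$ we have $\frac{\rd}{\rd t}\int u\phi=-\int Uu\phi\geq-\int U\rd\mu$.
Hence the nonnegative function $g=1-u(1)/\phi$ satisfies $\|g\|_{L^1(\mu)}\leq5C_1\varepsilon_0\delta$, by \eqref{eq:massU}.
During $[1,2]$ the ratio $u/\phi$ evolves by the $Q$-semigroup, so
$$
\psi_2-\psi=-\log(1-P_1g).
$$
For $\varepsilon_0$ small, Lemma~\ref{lem:smoothing} gives $P_1g\leq1/2$ and $|\nabla(\psi_2-\psi)|\leq10C_0C_1\varepsilon_0\delta$ throughout $\Omega$.
Consequently
$$
|\eta_2-\eta_0|\leq\tfrac12|F_2-F_0|\leq10C_0C_1\varepsilon_0\,\delta.
$$
Choosing $\varepsilon_0$ with $10C_0C_1\varepsilon_0\leq c_2/2$, we deduce from \eqref{eq:time2} that $\eta_0\geq c_2\delta/2$ for $\omega=v$ and $s\in I$.
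\end{proof}

\subsection{Every direction has a light cap}

Let $\Sigma$ be the covariance matrix of $\mu$.
Let $\sigma^2$ be its second largest eigenvalue, counted with multiplicity, and let $\sigma_v^2=v\cdot\Sigma v$.
Note that $0<\sigma\leq\pi/2$.
The bound on the diameter forces the two caps to be narrow, and this makes one of them light.

\begin{lem}
\label{lem:mass}
For every unit vector $v$ and every $b\leq b_0$,
$$
m(v,b)\leq\min\Big\{\sigma_v^2,\ C\,\frac{b^{7/2}}{\sigma_v\,\sigma}\Big\}.
$$
\end{lem}
\begin{proof}
We may assume that both caps are nonempty.
For $x\in A_-$ and $y\in A_+$ we have
\begin{equation}
\label{eq:far}
(y-x)\cdot v>2\pi-10b-(a_+-a_-)\geq\pi-10b\geq2.
\end{equation}
So on one of the caps $x\cdot v$ differs from its mean by at least $1$.
The first bound follows from Chebyshev's inequality.

By \eqref{eq:far} such pairs also satisfy $\cos s\leq5b$.
Then \eqref{eq:midpoint} reads $\sqrt{\phi^2(x)\phi^2(y)}\leq25b^2\phi^2(\frac{x+y}2)$, and the Pr\'ekopa-Leindler inequality gives
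\begin{equation}
\label{eq:PL}
m(v,b)\leq\sqrt{\mu(A_-)\mu(A_+)}\leq25b^2\mu(K),\qquad K=\tfrac12(A_-+A_+).
\end{equation}

We claim that $K$ is small.
Each cap lies in a slab of thickness $5b$ orthogonal to $v$, and so does $K$.
Let $\Pi$ be the orthogonal projection onto $v^\perp$.
By \eqref{eq:far} and the diameter bound,
$$
|\Pi(y-x)|^2\leq\pi^2-(\pi-10b)^2\leq64b\qquad\mbox{for all }x\in A_-,\ y\in A_+.
$$
Since $\frac{x+y}2-\frac{x'+y'}2=\frac{x-y'}2+\frac{y-x'}2$, the set $\Pi K$ has diameter at most $8\sqrt b$.
For any unit vector $v'\perp v$, the projection of $K$ onto the plane spanned by $v$ and $v'$ thus has area at most $40b^{3/2}$.

It remains to choose $v'$.
The nonnegative matrix $\Sigma'=\Sigma-\sigma_v^{-2}(\Sigma v)\otimes(\Sigma v)$ annihilates $v$.
It is a rank-one perturbation of $\Sigma$, so its largest eigenvalue is at least $\sigma^2$ by interlacing.
Let $v'\perp v$ be a corresponding unit eigenvector.
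The marginal of $\mu$ on the plane spanned by $v$ and $v'$ is log-concave, and its covariance has determinant
$\sigma_v^2\,(v'\cdot\Sigma'v')\geq\sigma_v^2\sigma^2$.
A planar log-concave density is bounded by a universal constant divided by the square root of this determinant \cite[Theorem 5.14]{LV}.
Hence $\mu(K)\leq Cb^{3/2}/(\sigma_v\sigma)$, and \eqref{eq:PL} gives the second bound.
\end{proof}

\begin{cor}
\label{cor:excess}
Under Assumption~\ref{ass:smooth} with $n\geq2$, all distinct $x,y\in\Omega$ satisfy
$$
F(x,y)\geq2\tan s+c\,\frac{\sigma^2}{\log(\pi/\sigma)}\,\mathbf 1_I(s).
$$
\end{cor}
\begin{proof}
Fix a pair with $s\in I$ and take $v=\omega$.
If $\sigma_v^2\leq\varepsilon_0b_0^3$, the first bound of Lemma~\ref{lem:mass} allows us to apply Proposition~\ref{prop:cap} with $b=b_0$.
Otherwise $\sigma_v$ is bounded below by a universal constant, and the second bound gives $m(v,b)\leq C(\sqrt b/\sigma)\,b^3$.
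Proposition~\ref{prop:cap} then applies with $b=c_3\sigma^2\leq b_0$, for a small universal $c_3$.
Since $\sigma\leq\pi/2$, in both cases $\eta_0(x,y)\geq c\sigma^2/\log(\pi/\sigma)$.
Finally $F=2\tan(s+\eta_0)\geq2\tan s+2\eta_0$.
\end{proof}

\section{The conditioned logarithmic Sobolev inequality}
\label{sec:main}

We return to the general setting and state the main result.
For a probability measure $q$ we write $\H_\mu(q)=\int\log\frac{\rd q}{\rd\mu}\,\rd q$ for its relative entropy, and $\mathcal W_2$ denotes the quadratic Wasserstein distance.

\begin{theo}
\label{theo:main}
Let Assumption~\ref{ass:general} hold, and let $\rho=\rho(\mu)$.
\begin{enumerate}
\item
One has
$$
\lambda_2-\lambda_1\geq\rho\geq\frac{3\pi^2}{D^2},
$$
and the constant $3\pi^2$ is optimal in every dimension.
\item
If $n\geq2$ and $\sigma^2$ is the second largest eigenvalue of the covariance matrix of $\mu$, then
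\begin{equation}
\label{eq:remainder}
\rho\geq\frac{3\pi^2}{D^2}+c\,\frac{\sigma^2}{D^4\log(D/\sigma)},
\end{equation}
where $c>0$ is universal.
\item
If $n\geq2$, $V=0$ and $\wid$ is the minimal width of $\Omega$, then
\begin{equation}
\label{eq:width}
\lambda_2-\lambda_1\geq\rho\geq\frac{3\pi^2}{D^2}+c_n\,\frac{\wid^2}{D^4\log(2D/\wid)},
\end{equation}
where $c_n>0$ depends only on $n$.
No remainder $c_n\wid^p/D^{p+2}$ with $p<2$ is possible.
\item
The law $q_t$ of the $Q$-process satisfies, whenever $\H_\mu(q_0)<\infty$,
$$
\H_\mu(q_t)\leq e^{-6\pi^2t/D^2}\H_\mu(q_0),\qquad\mathcal W_2(q_t,\mu)\leq e^{-3\pi^2t/D^2}\,\frac D\pi\sqrt{\tfrac23\H_\mu(q_0)}.
$$
Moreover $P_t$ is a contraction from $L^p(\mu)$ to $L^r(\mu)$ whenever $p>1$ and $r-1\leq(p-1)e^{6\pi^2t/D^2}$.
\end{enumerate}
\end{theo}

The first item shows that passing from variance to entropy costs nothing in the fundamental gap inequality.
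Its proof uses only Theorem~\ref{theo:AC} and Proposition~\ref{prop:criterion}.
The second and third items are, as far as we know, new even for the spectral gap.

\begin{proof}
By scaling we may assume $D=\pi$.
Choose smooth uniformly convex domains $\Omega_k\uparrow\Omega$ with $\bar\Omega_k\subset\Omega$.
Extend $V$ to a convex Lipschitz function on $\R^n$, and let $V_k\to V$ be mollifications.
Each pair $(\Omega_k,V_k)$ satisfies Assumption~\ref{ass:smooth}.

The first eigenvalues converge, because $C_c^\infty(\Omega)$ is dense in $H^1_0(\Omega)$.
By compactness and simplicity of $\lambda_1$, the ground states, extended by zero, converge to $\phi$ in $L^2$.
Hence $\mu_k\to\mu$ in total variation, and the covariance matrices converge.
Inequality \eqref{eq:LSI} passes to the limit for each Lipschitz $f$, so $\rho\geq\limsup\rho(\mu_k)$.

\begin{enumerate}
\item
Theorem~\ref{theo:AC} and Corollary~\ref{cor:linear} with $\gamma=0$ give $\rho(\mu_k)\geq3$.
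For optimality, take $V=0$ and the box $(0,1)\times(0,\varepsilon)^{n-1}$ with $\varepsilon\leq1$.
Its gap is $3\pi^2$ and $D^2=1+(n-1)\varepsilon^2$.
Therefore
\begin{equation}
\label{eq:box}
\rho-\frac{3\pi^2}{D^2}\leq\lambda_2-\lambda_1-\frac{3\pi^2}{D^2}\leq3\pi^2(n-1)\varepsilon^2.
\end{equation}
\item
Apply Corollaries~\ref{cor:excess} and~\ref{cor:linear} to $\mu_k$, and let $k\to\infty$.
\item
For a unit vector $v$, let $\bar x_v$ be the mean of $x\cdot v$ under $\mu$.
Integrating by parts,
$$
1=-2\int(x\cdot v-\bar x_v)\,\phi\,\partial_v\phi\leq2\sigma_v\sqrt{\lambda_1}.
$$
Thus $\sigma^2\geq1/(4\lambda_1)$.
By John's theorem $\Omega$ contains a ball of radius $\wid/(2n)$, so $\lambda_1\leq C_n/\wid^2$.
Since $\sigma\mapsto\sigma^2/\log(D/\sigma)$ is increasing, \eqref{eq:width} follows from \eqref{eq:remainder}.
The boxes in \eqref{eq:box} have $\wid=\varepsilon$, which excludes $p<2$.
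\item
These are classical consequences of \eqref{eq:LSI}.
For the decay of entropy and hypercontractivity see \cite{Gross} and \cite[Section 5.2]{BGL}.
For the transport inequality $\mathcal W_2^2(q,\mu)\leq\frac2\rho\H_\mu(q)$ see \cite{OV,BoGL}.\qedhere
\end{enumerate}
\end{proof}

We close with two comments on the rates.
First, Proposition~\ref{prop:criterion} also accounts for the discrepancy observed in \cite{CM} for the neutral Kimura equation, where displacement convexity gives the rate $3$ and the gap is $4$.
In Shahshahani arclength the conditioned stationary measure is proportional to $\cos^3x\,\rd x$ on $(-\frac\pi2,\frac\pi2)$.
Then $F\geq3\tan s$, and $\Phi=\sin$ gives $\rho=4$, the classical value for $\Sph^4$ \cite{MW}.

Second, the logarithm in \eqref{eq:remainder} and \eqref{eq:width} enters at a single place, namely through the function $\kappa$ in Step~1 of Proposition~\ref{prop:cap}.
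Our barrier must allow the direction $\omega$ to rotate a little at each dyadic value of $\xi$ between $b$ and $1$.
We expect that the convexity of $\Omega$ prevents these rotations from accumulating, and that both inequalities hold without the logarithm.
This is not proved here.

\end{document}
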